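\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathfrak c}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\TT}{\mathcal T}
\newcommand{\ST}{\mathcal S}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[SUBSPACES OF PRIME BANACH SPACES]{EVERY BANACH SPACE WHICH DOES NOT CONTAIN $\ell_\infty$ EMBEDS INTO A PRIME SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
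We embed every real Banach space which contains no copy of $\ell_\infty$ isometrically into a prime Banach space $X$ isomorphic to its square. Hence a Banach space embeds into a prime space if and only if it embeds into $\ell_\infty$ or does not contain $\ell_\infty$. In particular there is no bound on the densities of prime spaces. The space $X$ is a quotient of an $L_1$-predual by a copy of $c_0$, and its operators form, modulo weakly compact ones, a fixed separable algebra. No additional set-theoretic axioms are used.
\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces are real, and $X\sim Y$ means that $X$ and $Y$ are isomorphic. An infinite-dimensional space is \emph{prime} if it is isomorphic to each of its infinite-dimensional complemented subspaces. Pe\l czy\'nski \cite{pelczynski} proved that $c_0$ and $\ell_p$ for $1\le p<\infty$ are prime, and Lindenstrauss \cite{lindenstrauss67} added $\ell_\infty$. Their proofs have two steps. First, each infinite-dimensional complemented subspace $Y$ of $X$ contains a complemented copy of $X$. Second, $X$ has the Schroeder--Bernstein property, that is, any such $Y$ is isomorphic to $X$.

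The second step is not automatic, as was shown by Gowers \cite{gowers} and, among $C(K)$ spaces, by Koszmider \cite{sb}. In the classical examples it follows from an isomorphism of $X$ with its infinite $c_0$-sum or $\ell_p$-sum. No other prime space admits such an isomorphism. Gowers and Maurey \cite{gm} obtained a prime space of a different kind, which is indecomposable and isomorphic to its hyperplanes. They also discussed the problem of finding examples with nontrivial complemented subspaces. A weaker property was studied by Argyros and Raikoftsalis \cite{ar}. Apart from $\ell_\infty$, all the prime spaces which we know from the literature are separable.

In this paper we determine the subspaces of prime spaces. There is one evident restriction: $\ell_\infty$ is injective, so a prime space which contains it is isomorphic to it. We prove that there are no others (Theorem \ref{main}):
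\begin{quote}\it
Every Banach space which does not contain $\ell_\infty$ is isometric to a subspace of a prime Banach space $X$ such that $X\sim X^2$.
\end{quote}
Thus every reflexive space, every $c_0(\Gamma)$ and every $L_1(\mu)$, whatever its density, lies in a prime space. The closest earlier results concern indecomposable spaces. Separable uniformly convex spaces embed into spaces on which each operator is scalar plus compact \cite{seven}, and under the generalized continuum hypothesis there are indecomposable $C(K)$ spaces of arbitrarily large density \cite{kss}.

The general plan comes from \cite{gm}: one prescribes an algebra of operators, removes all other operators up to a small ideal, and reads off the complemented subspaces from $K$-theory. As in \cite{few,sb}, our small ideal consists of the weakly compact operators. The algebra $A$ is a relative of the Cuntz algebras \cite{cuntz}. We build an $A$-module $X_+$ by repeated push-outs, in the tradition of \cite{bp,lopezabad}. The space $X$ is the quotient of $X_+$ by a copy of $c_0$ which is almost invariant under $A$. Passing to this quotient creates an operator of Fredholm index one, without which the Schroeder--Bernstein property would fail (Remark \ref{remarksb}).

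The main difficulty is to remove the unwanted operators while knowing nothing about the given space except that it omits $\ell_\infty$. Along certain copies of $c_0$ we attach trees of small subspaces of $\ell_\infty$. The nodes of a tree are operators from such subspaces into $X$ itself, and each node carries a subspace slightly larger than its domain. By a diagonal argument going back to Kurepa \cite{kurepa}, an unwanted operator produces a branch through one of the trees, and hence an operator defined on all of $\ell_\infty$. On the other hand, a branch through one tree forces a branch through an earlier tree, so there are none. This ordering of the trees is obtained from ladders on stationary sets, a device of Shelah and others in the theory of abelian groups (see \cite{em}).

Section 2 collects classical results and Section 3 contains the construction. In Section 4 we show that the trees have no long branches, and in Section 5 we describe the operators. Section 6 deals with the idempotents of $A$. It adapts a part of the Pimsner--Voiculescu argument \cite{pv}, using Berg's rotation technique \cite{berg}. Related $L^p$ computations are in \cite{phillips}, and purely infinite quotients of operator algebras are studied in \cite{ahk}. The last section contains the proof that $X$ is prime.

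\section{Some classical results on $\ell_\infty$ and on $L_1$-preduals}

Operators are bounded and linear, and $(e_n)$ is the usual basis of $c_0\subseteq\ell_\infty$. A space is \emph{$\ell_\infty$-free} if it has no subspace isomorphic to $\ell_\infty$.

\begin{theorem}\label{rosenthal}\cite{rosenthal}
A Banach space $Z$ is $\ell_\infty$-free if and only if $Se_n\to0$ for every operator $S:\ell_\infty\to Z$. In this case every such operator is weakly compact.
\end{theorem}

The next two consequences are known (see \cite{cg} for the first).

\begin{corollary}\label{threespace}
If $Z_0$ and $Z/Z_0$ are $\ell_\infty$-free, then so is $Z$.
\end{corollary}

\begin{proof}
Let $\pi$ be the quotient map, and suppose that $S:\ell_\infty\to Z$ satisfies $\inf\|Se_n\|>0$. As $\pi S$ is weakly compact, the measures in the range of $(\pi S)^*$ are absolutely continuous with respect to a single measure on $\beta\N$ (see \cite{du}). Choose an infinite $M\subseteq\N$ such that $\overline M\setminus M$ is null for this measure and $\sum_{n\in M}\|\pi Se_n\|<\infty$. Lift the vectors $\pi Se_n$, $n\in M$, to an absolutely summable sequence $(z_n)$. Then $y\mapsto Sy-\sum y_nz_n$ maps $\ell_\infty(M)$ into $Z_0$, contrary to \ref{rosenthal}.
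\end{proof}

\begin{corollary}\label{sums}
Countable $c_0$-sums and $\ell_1$-sums of $\ell_\infty$-free spaces are $\ell_\infty$-free. So is $C(\Omega,V)$, if $V$ is $\ell_\infty$-free and $\Omega$ is compact, metrizable and totally disconnected.
\end{corollary}

\begin{proof}
In each case the identity is the strong limit of projections $P_k$ onto finite sums of $\ell_\infty$-free spaces. If $\inf\|Se_n\|>\varepsilon>0$, choose increasing $n_k$ and norm one functionals $\psi_k$ with $\psi_k((S-P_kS)e_{n_k})>\varepsilon$. The functionals $\psi_k\circ(S-P_kS)$ are weak$^*$ null on $\ell_\infty$, which contradicts Phillips' lemma.
\end{proof}

\begin{theorem}\label{propertyv}\cite{lindenstrauss64,jz}
Suppose that for all finite-dimensional $G\subseteq L$ and all $\varepsilon>0$, each contraction $G\to Z$ extends to an operator $L\to Z$ of norm at most $1+\varepsilon$. Then $Z^*$ is isometric to an $L_1$-space, and every operator defined on $Z$ which is not weakly compact is an isomorphism on some copy of $c_0$.
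\end{theorem}

\begin{fact}\label{dp}
If $Z^*$ is isomorphic to a complemented subspace of an $L_1$-space, then $Z$ has the Dunford--Pettis property (see \cite{du}). Hence for each weakly compact $T:Z\to Z$ the operator $T^2$ is compact and $Id+T$ is Fredholm of index zero.
\end{fact}

\section{The construction and its notation}

Let $\W$ be the set of finite words in the letters $0,1,2$, and let $\Z_2$ be the group of $2$-adic integers. Given maps $\rho_0,\rho_1,\rho_2$ and $w=w_1\dots w_k\in\W$, put $\rho_w=\rho_{w_1}\circ\dots\circ\rho_{w_k}$.

\begin{lemma}\label{omega}
There are a compact metrizable totally disconnected space $\Omega$, homeomorphisms $\rho_0,\rho_1,\rho_2$ of $\Omega$ onto three clopen sets which partition $\Omega$, and a continuous $d:\Omega\to\Z_2$ such that
\begin{enumerate}
\item $d\circ\rho_i=d+1$ for each $i$,
\item each nonempty clopen set includes a set $\rho_w(\{d\equiv j \bmod 2^k\})$,
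\item for each clopen $U$ there is a clopen $U'$ with $U'=\rho_2(U)\cup\rho_1(U')$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{0,1,2\}^\N\times\Z_2$ put $\rho_i(x,y)=(ix,y+1)$ and $d(x,y)=y$. Consider the smallest Boolean algebra of regular open sets which contains the clopen sets and is closed under images and preimages by the $\rho_i$ and under $U\mapsto\sup_{n\ge0}\rho_1^n\rho_2(U)$. It is countable, and the clopen sets are dense in it. Let $\Omega$ be its Stone space, with the induced maps.
\end{proof}

We use the following notation:
\begin{itemize}
\item $[w]=\rho_w(\Omega)$.
\item $\Theta$ is the set of maps $\theta_{u,v}=\rho_v\rho_u^{-1}:[u]\to[v]$, where $u,v\in\W$ have no common last letter. The \emph{orbit} of $\omega$ is the set of all points $\theta\omega$.
\item $C_\theta$ is the operator on $\ell_\infty(\Omega)$ which sends $y$ to $y\circ\theta$, extended by zero.
\item $A_0$ is the set of finite sums $\sum\varphi_\theta C_\theta$, where each $\varphi_\theta$ is locally constant and vanishes off the domain of $\theta$. Its norm closure is $A$.
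\end{itemize}

A composition of members of $\Theta$ is a restriction of a member of $\Theta$ to a clopen set, so $A$ is a separable unital Banach algebra. Distinct members of $\Theta$ do not agree at any point. Indeed, if $\theta_{u,v}$ and $\theta_{ur,v'}$ agree somewhere, then so do $\rho_{vr}$ and $\rho_{v'}$. By \ref{omega}(1) the words $vr$ and $v'$ have equal length, so they are equal and $r$ is empty. Consequently
\[
\Big\|\sum\varphi_\theta C_\theta\Big\|=\sup_{\omega\in\Omega}\sum_\theta|\varphi_\theta(\omega)|,
\]
and the norm is the same when $A$ acts on $C(\Omega)$.

\begin{definition}
A \emph{module} is a Banach space $Z$ with a contractive unital action of $A$ such that $\|z\|=\max(\|\chi_Uz\|,\|z-\chi_Uz\|)$ for all $z\in Z$ and all clopen $U\subseteq\Omega$. A \emph{morphism} is an $A$-linear operator.
\end{definition}

The closed submodule generated by a set is denoted by $\langle\cdot\rangle$. Closed submodules and quotients of modules are modules. So are $\ell_\infty(\Omega)$ and $c_0(O,V)$, for an orbit $O$ and a Banach space $V$. Let $A[V]$ be the closure of $A_0\otimes V$ in $C(\Omega,\ell_1(\Theta,V))$, where $\varphi C_\theta\otimes v$ is the function with $\theta$-th coordinate $\varphi v$ and other coordinates zero. This is the free module on $V$: each contraction from $V$ into a module extends uniquely to a contractive morphism. To see this, use the triangle inequality on each piece of a clopen partition on which the coefficients are constant.

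\begin{lemma}\label{norming}
If $Z$ is a module and $z\in Z$, then there are a contractive morphism $h:Z\to\ell_\infty(\Omega)$ and $\omega\in\Omega$ with $h(z)(\omega)=\|z\|$.
\end{lemma}

\begin{proof}
Using finer and finer partitions, find $\omega$ such that $\|\chi_Uz\|=\|z\|$ for all clopen $U\ni\omega$. Take a functional $\psi$ dominated by the seminorm $y\mapsto\inf_{U\ni\omega}\|\chi_Uy\|$ with $\psi(z)=\|z\|$. Then $\psi(\varphi y)=\varphi(\omega)\psi(y)$ for locally constant $\varphi$. Put $h(y)(\theta\omega)=\psi(C_\theta y)$, and let $h(y)$ vanish off the orbit of $\omega$.
\end{proof}

Let $Z$ be a module, let $G\subseteq L$ be Banach spaces and let $g:G\to Z$ be a contraction. Consider all pairs $(h,k)$, where $h$ is a contractive morphism from $Z$ into some module, $k$ is a contraction from $L$ into the same module, and $k|G=hg$. Equip $Z\oplus(A_0\otimes L)$ with the seminorm
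\[
\Big\|z+\sum a_j\otimes v_j\Big\|=\sup_{(h,k)}\Big\|hz+\sum a_jkv_j\Big\|.
\]
Its Hausdorff completion is a module, obtained by \emph{attaching the cell $L$ along $g$}. A \emph{complex} over a module $X_0$ is obtained by attaching a well-ordered family of cells $c=(L_c,G_c,g_c)$, taking completed unions at limit steps. We write $\iota_c$ for the natural contraction from $L_c$ into the complex.

A morphism $h$ of norm at most $r$ on a complex is therefore defined by recursion. One chooses it on $X_0$, and then for each cell one chooses $h\iota_c$, of norm at most $r$, extending $hg_c$. For morphisms into $\ell_\infty(\Omega)$ this amounts to choosing the functionals
\[
h_{c,\omega}(v)=h(\iota_cv)(\omega)\qquad(v\in L_c)
\]
separately for each $\omega$, and the Hahn--Banach theorem always provides a choice. By \ref{norming}, a complex thus embeds isometrically into any complex obtained from it by adding cells or by enlarging the spaces $L_c$.

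Next we describe the largest cells. Let $\kappa$ be the cofinality of $\cc$. Write $\ell_\infty$ as the union of a strictly increasing chain $(\Lambda_\gamma)_{\gamma<\kappa}$ of closed subspaces of density less than $\cc$, where $\Lambda_0=c_0$ and $\Lambda_\gamma=\overline{\bigcup_{\beta<\gamma}\Lambda_\beta}$ for limit $\gamma$. Let $\TT$ be a tree of height at most $\kappa$, possibly with many minimal nodes. A \emph{thread} consists of functionals $\psi\in c_0^*$ and $\psi_t\in\Lambda_{\hgt(t)+1}^*$ for $t\in\TT$, all of norm at most one, such that $\psi_t$ extends $\psi$ and each $\psi_s$ with $s<t$. Let $Y(\TT)$ be the Hausdorff completion of the algebraic sum $c_0\oplus\bigoplus_{t}\Lambda_{\hgt(t)+1}$ under the supremum over all threads.

By the Hahn--Banach theorem, threads of a downward closed $\ST\subseteq\TT$ extend to $\TT$. So $c_0\subseteq Y(\ST)\subseteq Y(\TT)$ isometrically. The dual ball of $Y(\TT)$ is the set of threads. The natural contraction $j_t:\Lambda_{\hgt(t)+1}\to Y(\TT)$ extends the identity of $c_0$ and each $j_s$ with $s<t$.

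Now fix a module $X_0$ and a closed linear subspace $N\subseteq X_0$, not necessarily a submodule, such that \emph{$X_0/N$ is $\ell_\infty$-free}. The quotient map by $N$ is always denoted by $q$. Fix also
\begin{itemize}
\item an infinite cardinal $\mu=\mu^{\cc}\ge|X_0|$, and $\lambda=\mu^+$,
\item pairwise disjoint stationary sets $\Gamma_i\subseteq\lambda$ for $i<\lambda$, where $\Gamma_i$ consists of ordinals of countable cofinality greater than $i$,
\item for each $\delta\in\bigcup_i\Gamma_i$, an increasing sequence $(\eta_\delta(n))_{n\in\N}$ cofinal in $\delta$,
\item infinite, pairwise almost disjoint sets $b_\sigma\subseteq\N$ for $\sigma\in\{0,1\}^\N$,
\item the spaces $F(\alpha)=(\bigoplus_{n\in\N}\ell_1(\alpha))_{c_0}$, with unit vectors $f_{n,\xi}$ for $\xi<\alpha$.
\end{itemize}
The norm of a functional $\psi$ on $F(\alpha)$ is $\sum_n\sup_\xi|\psi(f_{n,\xi})|$. An element of a complex is \emph{simple} if it is the sum of an element of $X_0$ and finitely many \emph{terms} $\varphi C_\theta\iota_c(v)$, where $\varphi C_\theta\in A_0$ and $v$ is finitely supported whenever $L_c$ is some $F(\alpha)$. Simple elements are dense. A sequence $(x_n)$ of simple elements is \emph{admissible} if $\sum_n|\psi(x_n)|\le\frac12\|\psi\|$ for all functionals $\psi$.

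We define an increasing continuous chain of complexes $X_\alpha$, $\alpha<\lambda$, over $X_0$. The passage from $X_\alpha$ to $X_{\alpha+1}$ has four parts.
\begin{enumerate}
\item[(a)] For each pair $G\subseteq L$ of finite-dimensional spaces, up to isometry, and each contraction $g:G\to X_\alpha$ with simple values, attach a \emph{finite cell} $L$ along $g$.
\item[(b)] Choose an admissible sequence $(x^\alpha_n)_n$ in $X_\alpha$. Attach a copy $F_\alpha$ of $F(\alpha+1)$ along the zero subspace, and enlarge each earlier cell $F_i$ to $F(\alpha+1)$. The unit vectors $f^i_{n,\xi}$ of $F_i$ are called \emph{markers}.
\item[(c)] If $\alpha=\delta\in\Gamma_i$, put $D_\delta=\langle x^i_n,f^i_{n,\eta_\delta(n)}:n\in\N\rangle$. For each $\sigma$ attach a \emph{tree cell} $Y_{\delta,\sigma}$, at first equal to $c_0$, along the contraction $g_{\delta,\sigma}:c_0\to X_\delta$ given by
\[
g_{\delta,\sigma}(e_n)=
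\begin{cases}
\frac12\big(f^i_{n,\eta_\delta(n)}+\sigma(n)x^i_n\big)&\text{if }n\in b_\sigma,\\
0&\text{otherwise.}
\end{cases}
\]
We say that this cell \emph{uses} the markers $f^i_{n,\eta_\delta(n)}$ with $n\in b_\sigma$.
\item[(d)] Enlarge each $Y_{\delta,\sigma}$ with $\delta\le\alpha$ to $Y(\TT^\alpha_{\delta,\sigma})$. Here $\TT^\alpha_{\delta,\sigma}$ is the tree, ordered by extension, of all contractions $t:\Lambda_\gamma\to X_\alpha/N$ with $\gamma<\kappa$ such that
\begin{equation}\label{node}
t(c_0)\subseteq X_\delta/N\quad\text{and}\quad\inf_{n\in b_\sigma}\dist(te_n,qD_\delta)>0.
\end{equation}
\end{enumerate}

By induction $|X_\alpha|\le\mu$. So the choices in (b) can be made in such a way that each admissible sequence in any $X_\alpha$ equals $(x^i_n)_n$ for unboundedly many $i<\lambda$. Finally let
\begin{itemize}
\item $X_+=\bigcup_{\alpha<\lambda}X_\alpha$ and $X=X_+/N$,
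\item $\TT_{\delta,\sigma}=\bigcup_\alpha\TT^\alpha_{\delta,\sigma}$, the tree of all contractions $t:\Lambda_\gamma\to X$ which satisfy \eqref{node}.
\end{itemize}

The module $X_+$ is a complex. Its cells are the finite cells, the spaces $F_i=F(\lambda)$ and the spaces $Y_{\delta,\sigma}=Y(\TT_{\delta,\sigma})$, ordered by the moment at which they were first attached. By (a) and the density of simple elements, $X_+$ satisfies the hypothesis of \ref{propertyv}.

For the simple elements chosen in (a) and (b) we fix expressions in terms of the cells of $X_\alpha$. A set $J$ of cells is \emph{closed} if it contains
\begin{itemize}
\item with a finite cell, the cells which occur in its attaching map,
\item with $Y_{\delta,\sigma}$, where $\delta\in\Gamma_i$, the cell $F_i$,
\item with $F_i$, the cells which occur in the elements $x^i_n$.
\end{itemize}
Then $X(J)\subseteq X_+$ denotes the complex over $X_0$ with the cells from $J$. Each separable subspace of $X_+$ lies in $X(J)$ for some countable closed $J$.

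\begin{lemma}\label{retraction}
Each contraction $F_i\to X_i$ extends to a contractive morphism $\langle X_i,F_i\rangle\to X_i$ which is the identity on $X_i$. Moreover $\langle F_i\rangle=A[F_i]$, and $q$ is isometric on it.
\end{lemma}

\begin{proof}
A contractive morphism $X_+\to\ell_\infty(\Omega)$ can be prescribed independently on $X_i$ and on $F_i$. By \ref{norming}, $\langle X_i,F_i\rangle$ is therefore $X_i$ with $F_i$ attached along zero. For the last statement use the morphisms which vanish on $X_i$.
\end{proof}

\section{Operators from $\ell_\infty$}

The first two lemmas rest on the following observation. Suppose that the sets $M_\beta\subseteq\N$ are almost disjoint and $y_\beta\in\ell_\infty(M_\beta)$ have norm one. Then
\begin{equation}\label{ad}
\dist(y_{\beta_1}+\dots+y_{\beta_k},c_0)\le1\quad\text{for all distinct }\beta_1,\dots,\beta_k.
\end{equation}
The ultrafilter argument in the next proof is that of \cite{bmr}.

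\begin{lemma}\label{tree}
If $\TT$ has no chain of cardinality $\kappa$ and $Y_0\subseteq Y(\TT)$ is a closed separable subspace, then $Y(\TT)/Y_0$ is $\ell_\infty$-free.
\end{lemma}

\begin{proof}
Suppose that $S:\ell_\infty\to Y(\TT)/Y_0$ is an embedding. Fix infinite almost disjoint sets $M_\beta$ for $\beta<\kappa$. If $\ST$ is the downward closure of fewer than $\kappa$ nodes, then $Y(\ST)$ has density less than $\cc$. So we can choose an increasing sequence $(\ST_\beta)_{\beta<\kappa}$ of such subtrees, norm one vectors $y_\beta\in\ell_\infty(M_\beta)$, and liftings $z_\beta\in Y(\ST_{\beta+1})\setminus Y(\ST_\beta)$ of $Sy_\beta$. We start with $\ST_0$ such that $Y_0\subseteq Y(\ST_0)$ and $S(c_0)\subseteq Y(\ST_0)/Y_0$. By \eqref{ad}, every finite sum of distinct $z_\beta$ has distance at most $\|S\|$ from $Y(\ST_0)$.

Since $\kappa$ is regular and uncountable, there are $\varepsilon>0$, $m\in\N$ and a set $I\subseteq\kappa$ of cardinality $\kappa$ such that for $\beta\in I$ the following hold:
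\begin{itemize}
\item some thread $\psi^\beta$ vanishes on $Y(\ST_\beta)$ and satisfies $\psi^\beta(z_\beta)>3\varepsilon$,
\item $z_\beta$ is within $\varepsilon$ of a vector $z'_\beta$ in the sum of $c_0$ and the ranges of the maps $j_t$ for $m$ nodes $t=t_{\beta,1},\dots,t_{\beta,m}$ of $\ST_{\beta+1}$.
\end{itemize}
Let $R_\beta$ be the finite set of minimal nodes of $\TT\setminus\ST_\beta$ which are $\le t_{\beta,l}$ for some $l$. These sets are pairwise disjoint.

Take a uniform ultrafilter $\mathcal U$ on $I$. For each $l\le m$, the nodes $t$ with $\{\gamma:t\le t_{\gamma,l}\}\in\mathcal U$ form a chain. These chains have cardinality less than $\kappa$, so $R_\beta$ misses them for all large $\beta$. Hence for each $k$ we can choose $\beta_1<\dots<\beta_k$ in $I$ so that no $t_{\beta_j,l}$ is above or equal to a node of $R_{\beta_i}$ when $i<j$.

The upward closures of the sets $R_{\beta_j}$ are then pairwise disjoint. Let $\psi$ agree with $\psi^{\beta_j}$ on the $j$-th of them, and let it be zero at all other nodes and on $c_0$. This is a thread, because $\psi^{\beta_j}$ vanishes at the predecessors of $R_{\beta_j}$. It vanishes on $Y(\ST_0)$, and $\psi(z'_{\beta_j})=\psi^{\beta_j}(z'_{\beta_j})$. So $\psi(z_{\beta_j})>\varepsilon$ for each $j$, and $k\varepsilon\le\|S\|$. This is impossible for large $k$.
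\end{proof}

\begin{lemma}\label{support}
Let $S:\ell_\infty\to X$ be an operator and let $b\subseteq\N$ be infinite. There are an infinite $M\subseteq b$ and a countable closed $J$ such that $S(\ell_\infty(M))\subseteq X(J)/N$.
\end{lemma}

\begin{proof}
Suppose not, and fix infinite almost disjoint $M_\beta\subseteq b$ for $\beta<\omega_1$. Choose increasing countable closed sets $J_\beta$ with $S(c_0)\subseteq X(J_0)/N$, norm one vectors $y_\beta\in\ell_\infty(M_\beta)$, and liftings $z_\beta\in X(J_{\beta+1})\setminus X(J_\beta)$ of $Sy_\beta$. By \eqref{ad}, every finite sum of distinct $z_\beta$ has distance at most $\|S\|$ from $X(J_0)$.

For some $\varepsilon>0$ and uncountably many $\beta$ we have $\dist(z_\beta,X(J_\beta))>2\varepsilon$. For these $\beta$ choose a simple element $z'_\beta$ of $X(J_{\beta+1})$ within $\varepsilon/8$ of $z_\beta$. By \ref{norming} there are a contractive morphism $h^\beta:X_+\to\ell_\infty(\Omega)$ vanishing on $X(J_\beta)$ and a point $\omega_\beta$ such that $h^\beta(z'_\beta)(\omega_\beta)>\varepsilon$. We will combine any finite number of the $h^\beta$ into one contraction.

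First we isolate a finite part of $h^\beta$. We form a list of simple elements, starting with $z'_\beta$. At each moment $s_\beta$ denotes the set of pairs $(c,\theta)$ such that an element of the list has a term $\varphi C_\theta\iota_c(v)$ with $\varphi(\omega_\beta)\ne0$. We go through the cells which occur in $s_\beta$, from the latest to the earliest, and for each $(c,\theta)\in s_\beta$ we extend the list as follows.
\begin{itemize}
\item If $c$ is a finite cell, add $C_\theta g_c(v)$ for all $v$ in a basis of $G_c$.
\item If $c=Y_{\delta,\sigma}$ with $\delta\in\Gamma_i$, add $C_\theta f^i_{0,0}$. This just puts $(F_i,\theta)$ into $s_\beta$.
\item If $c=F_i$, add $C_\theta x^i_n$ for all $n<n_i$. Here $n_i$ is chosen so large that all markers $f^i_{n,\xi}$ in the list have $n<n_i$, and no marker $f^i_{n,\xi}$ with $n\ge n_i$ is used by two tree cells occurring in $s_\beta$.
\end{itemize}
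The number $n_i$ exists because two tree cells use only finitely many common markers. New terms involve only earlier cells, so the process ends. All its cells belong to $J_{\beta+1}$. Let $U_\beta$ be a clopen neighbourhood of $\omega_\beta$ on which all coefficients $\varphi$ in the list are constant.

Passing to an uncountable set of indices, we may assume that the $U_\beta$ are all equal and that the sets of cells occurring in the $s_\beta$ form a $\Delta$-system. Its root is included in some $J_*=J_{\beta_*}$. Take $k$ indices $\beta>\beta_*$ from this set, and a point $\omega$ of the common $U_\beta$. Each cell outside $J_*$ occurs in at most one of these $k$ sets $s_\beta$.

Define a contractive morphism $h:X_+\to\ell_\infty(\Omega)$ by recursion. It is zero on $X_0$ and on the cells from $J_*$. If $c\notin J_*$ and $(c,\theta)\in s_\beta$, put
\[
h_{c,\theta\omega}=\tfrac14h^\beta_{c,\theta\omega_\beta},
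\]
with the following correction when $c=F_i$. If $n\ge n_i$ and the marker $f^i_{n,\xi}$ is used by a cell $Y_{\delta,\sigma}$ with $(Y_{\delta,\sigma},\theta)\in s_\beta$, add
\[
\sigma(n)\Big(\tfrac14h^\beta(x^i_n)(\theta\omega_\beta)-h(x^i_n)(\theta\omega)\Big)
\]
to the value at this marker. The corrected functional has norm at most $\frac14+\frac18+\frac12<1$. All other functionals are chosen by the Hahn--Banach theorem.

We must check that the prescribed functionals agree with the attaching maps. No corrected marker occurs in a list, and both $h$ and $h^\beta$ vanish on $X(J_*)$. So each element $y$ of the list of $\beta$ satisfies
\begin{equation}\label{transport}
h(y)(\omega)=\tfrac14h^\beta(y)(\omega_\beta)
\end{equation}
as soon as $h(y)$ is defined. This gives the agreement for finite cells. For $(Y_{\delta,\sigma},\theta)\in s_\beta$ with $\delta\in\Gamma_i$ we need
\[
h(g_{\delta,\sigma}e_n)(\theta\omega)=\tfrac14h^\beta(g_{\delta,\sigma}e_n)(\theta\omega_\beta).
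\]
If $F_i\in J_*$, both sides vanish. Otherwise the equality follows from \eqref{transport} for $n<n_i$ and from the correction for $n\ge n_i$.

By \eqref{transport}, $h(z_\beta)(\omega)>\varepsilon/8$ for each of the $k$ indices. As $h$ vanishes on $X(J_0)$, we get $k\varepsilon/8\le\|S\|$ for every $k$, a contradiction.
\end{proof}

\begin{proposition}\label{nobranch}
None of the trees $\TT_{\delta,\sigma}$ has a chain of cardinality $\kappa$.
\end{proposition}

\begin{proof}
Otherwise take such a tree with $\delta$ minimal. The union of the chain is a contraction $S:\ell_\infty\to X$. By \eqref{node} there are $z_n\in X_\delta$ and $\varepsilon>0$ such that $Se_n=qz_n$ and $\dist(z_n,D_\delta+N)>\varepsilon$ for $n\in b_\sigma$. Apply \ref{support} to obtain $M\subseteq b_\sigma$ and $J$.

Enumerate the tree cells of $J$ which were attached at step $\delta$ or later as $Y_k=Y_{\delta_k,\sigma_k}$. Choose integers $m_k$ recursively so that the markers used by $Y_k$ with $n\ge m_k$ are not used by any $Y_l$ with $l<k$, and so that $\eta_{\delta_k}(m_k)\ge\delta$ whenever $\delta_k>\delta$. Call these markers \emph{reserved for $Y_k$}. Extend the basis projection of $c_0$ onto the span of $\{e_n:n<m_k\}$ to a contractive projection $P_k$ of $Y_k$ onto this span. Let $D\subseteq X(J)$ be the closed submodule generated by the images of all the spaces $\ker P_k$.

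\medskip
\noindent{\bf Claim.} \emph{We have $\dist(z,D)\ge\frac12\|z\|$ for $z\in X_0$, and $\dist(z,D)\ge\frac12\dist(z,D_\delta)$ for $z\in X_\delta$.}

\smallskip
\noindent Proof of the Claim. Let $\alpha\in\{0,\delta\}$, and let $h:X_\alpha\to\ell_\infty(\Omega)$ be a contractive morphism which vanishes on $D_\delta$ if $\alpha=\delta$. By \ref{norming} it is enough to extend $h$ to a morphism on $X_+$ of norm at most $2$ which vanishes on $D$. We proceed by recursion on the cells.

On $F_i$ keep the values at the markers which are already present at stage $\alpha$. Send any other marker $f^i_{n,\xi}$ to $-\sigma_k(n)h(x^i_n)$ if it is reserved for $Y_k$, and to zero if it is not reserved. By admissibility the resulting operator has norm at most $1+2\cdot\frac12$.

A reserved marker is present at stage $\alpha$ only if $\alpha=\delta=\delta_k$, and then $hg_{\delta_k,\sigma_k}=0$. Thus in all cases $hg_{\delta_k,\sigma_k}(e_n)=0$ for $n\ge m_k$, and on $Y_k$ we may use the operator $hg_{\delta_k,\sigma_k}P_k$. On all other cells extend the given values by the Hahn--Banach theorem. This proves the Claim.

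\medskip
Put $Z=X(J)/\overline{D+N}$. By the Claim, $S$ induces an operator $\ell_\infty(M)\to Z$ which maps each $e_n$ to a vector of norm at least $\varepsilon/2$. We reach a contradiction with \ref{rosenthal} by showing that $Z$ is $\ell_\infty$-free.

Let $J'\subseteq J$ consist of the cells $F_i$ and of the tree cells attached before step $\delta$. For $c\in J'$ choose a closed separable $L'_c$ with $G_c\subseteq L'_c\subseteq L_c$ which contains all vectors of $L_c$ occurring in the attaching maps of cells from $J$. For $c=F_i$ let it be spanned by markers. Let $B$ be the closed submodule generated by $X_0$, the spaces $\iota_c(L'_c)$ for $c\in J'$, and the cells from $J\setminus J'$. Then $D+N\subseteq B$.

Contractive morphisms on $X(J)$ which vanish on $B$ correspond to arbitrary families of contractions on the spaces $L_c/L'_c$. Hence
\[
X(J)/B=A[V],\qquad\text{where }V=\Big(\bigoplus_{c\in J'}L_c/L'_c\Big)_{\ell_1}.
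\]
Each summand is $\ell_\infty$-free. For the cells $F_i$ this follows from \ref{sums}, and for the tree cells from \ref{tree} and the minimality of $\delta$. So $X(J)/B$ is $\ell_\infty$-free by \ref{sums}.

By the Claim, the image of $X_0$ in $Z$ is isomorphic to $X_0/N$. The quotient of the image of $B$ by the image of $X_0$ is separable, because $A$ is separable, $J$ is countable and each $P_k$ has finite rank. Two applications of \ref{threespace} show that $Z$ is $\ell_\infty$-free.
\end{proof}

\section{Operators from $X_+$ into $X$}

\begin{lemma}\label{local}
If $T:X_+\to X$ is an operator and $(x_n)$ is a scalar multiple of an admissible sequence, then
\[
\dist\big(Tx_n,\,q\langle x_m:m\in\N\rangle\big)\to0.
\]
\end{lemma}

\begin{proof}
Suppose not. After scaling and passing to a subsequence, $\|T\|\le1$, the sequence is admissible, and all the distances exceed some $\varepsilon>0$. Choose $i$ such that $x_n=x^i_n$ and $Tx_n\in X_i/N$ for all $n$. The ordinals $\delta$ with $T(X_\delta)\subseteq X_\delta/N$ form a closed unbounded set, so there is one in $\Gamma_i$.

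Lemma \ref{retraction}, applied to the zero operator on $F_i$, gives $\dist(Tx_n,qD_\delta)>\varepsilon$. So for each $n$ there is $\sigma(n)\in\{0,1\}$ such that
\[
\dist\big(T(f^i_{n,\eta_\delta(n)}+\sigma(n)x_n),\,qD_\delta\big)>\varepsilon/2.
\]
Thus $t_0=Tg_{\delta,\sigma}$ is a minimal node of $\TT_{\delta,\sigma}$.

Let $\iota:Y_{\delta,\sigma}\to X_+$ be the natural contraction. Define nodes $t_\gamma:\Lambda_\gamma\to X$ for $\gamma<\kappa$ by
\[
t_{\gamma+1}=T\iota j_{t_\gamma},
\]
extending the union by continuity at limit steps. The contraction $t_{\gamma+1}$ extends $t_\gamma$, because $j_{t_\gamma}$ extends the identity of $c_0$ and each $j_{t_\beta}$ with $\beta<\gamma$. In particular it satisfies \eqref{node}. We have obtained a chain of cardinality $\kappa$, contrary to \ref{nobranch}.
\end{proof}

\begin{theorem}\label{few}
For each operator $T:X_+\to X$ there is $a\in A$ such that $T-qa$ is weakly compact.
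\end{theorem}

\begin{proof}
Fix $i<\lambda$ and put $v_n=f^i_{n,0}$. By \ref{retraction} the module $\langle v_n:n\in\N\rangle$ is $A[c_0]$, and $q$ is isometric on it. In it $\|av_n\|=\|a\|$, and the coordinate projections $P_M$ for $M\subseteq\N$ are contractive. By \ref{local} there are $w_n\in A[c_0]$ with $Tv_n-qw_n\to0$. Applying \ref{local} to subsequences we get
\begin{equation}\label{diagonal}
\lim_{n\in M}\|P_{\N\setminus M}w_n\|=0\quad\text{for every infinite }M\subseteq\N.
\end{equation}

Write $P_{\{n\}}w_n=a_nv_n$. If $\|w_n-a_nv_n\|>\varepsilon$, then with probability at least $1/4$ a random set $M$ satisfies $n\in M$ and $\|P_{\N\setminus M}w_n\|>\varepsilon/2$. If this were so for infinitely many $n$, a single $M$ would satisfy these conditions for infinitely many $n$, contrary to \eqref{diagonal}. Hence $Tv_n-qa_nv_n\to0$.

The sequence $(a_n)$ converges. Otherwise $\|a_{n_k}-a_{m_k}\|>\varepsilon$ for some $\varepsilon>0$ and some $n_1<m_1<n_2<\cdots$. Each element of $\langle v_{n_k}+v_{m_k}:k\in\N\rangle$ has equal coefficients at $v_{n_k}$ and $v_{m_k}$, so its distance from $a_{n_k}v_{n_k}+a_{m_k}v_{m_k}$ is at least $\varepsilon/2$. This contradicts \ref{local}.

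The limit may depend on $i$. But $|A|=\cc<\lambda$, so a single $a\in A$ is the limit for unboundedly many $i$. Put $T'=T-qa$, and let $(x_n)$ be admissible. Choose one of these $i$ so large that $x_n\in X_i$ and $T'x_n\in X_i/N$ for all $n$. As $T'v_n\to0$, Lemma \ref{local} for the sequence $(x_n+v_n)$ gives
\[
\dist\big(T'x_n,\,q\langle x_m+v_m:m\in\N\rangle\big)\to0.
\]
Apply \ref{retraction} to the contraction which sends $v_n$ to $-x_n$ and the other markers of $F_i$ to zero. The resulting morphism fixes $X_i$ and annihilates each $x_m+v_m$. So the above distance equals $\|T'x_n\|$.

Thus $T'x_n\to0$ for all admissible sequences. The basis of any copy of $c_0$ in $X_+$ is a summable perturbation of a multiple of such a sequence. By \ref{propertyv}, $T'$ is weakly compact.
\end{proof}

\section{The idempotents of $A$}

\begin{lemma}\label{factor}
For each nonzero $p\in A$ there are $b,c\in A$ with $bpc=1$.
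\end{lemma}

\begin{proof}
Write $p=\sum\varphi_\theta C_\theta$, where the $\varphi_\theta$ are continuous and $\sum|\varphi_\theta|$ converges uniformly. After multiplying $p$ on the right by a multiple of some $C_{\theta^{-1}}$, we may assume that $\varphi_{id}(\omega)=1$ at some point $\omega$. The other members of $\Theta$ have no fixed points. So $\|\chi_Up\chi_U-\chi_U\|<1$ for a small clopen $U\ni\omega$.

Let $U$ include $\rho_w(\{d\equiv j\bmod 2^k\})$. On each set $\{d\equiv r\bmod 2^k\}$ put $\tau=\rho_w\rho_0^l\rho_1$, where $0\le l<2^k$ and $r+l+1\equiv j\bmod 2^k$. Then $\tau$ is a homeomorphism of $\Omega$ onto a clopen subset of $U$. The composition operators $C_\tau$ and $C_{\tau^{-1}}$ belong to $A_0$, and $\|C_\tau pC_{\tau^{-1}}-1\|<1$. So $C_\tau pC_{\tau^{-1}}$ is invertible.
\end{proof}

We need only elementary properties of $K_0$, which hold over the reals (see \cite{blackadar,rosenberg}). It is invariant under passing to matrices, continuous under closures of increasing unions of Banach algebras, and split exact.

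Suppose that $Q,Q'$ are idempotents of a unital ring $\mathcal R$ whose difference lies in an ideal $\mathcal I$. Their \emph{difference class} $[Q,Q']\in K_0(\mathcal I)$ is $[(Q,Q')]-[(Q',Q')]$, computed in the split extension $\{(x,y)\in\mathcal R^2:x-y\in\mathcal I\}$. It is natural in the pair $(\mathcal R,\mathcal I)$. If $p\in\mathcal I$ is an idempotent orthogonal to $Q'$, and $Q$ is conjugate to $p+Q'$ by an invertible element of $1+\mathcal I$, then the definition gives $[Q,Q']=[p]$.

We introduce a Toeplitz extension of $A$.
\begin{itemize}
\item $\widetilde\Omega=\Omega\times\N$, where $\N=\{0,1,\dots\}$. The second coordinate is the \emph{level}. We identify $\W\times\Omega$ with $\widetilde\Omega$ by $(w,\omega)\mapsto(\rho_w\omega,|w|)$.
\item For $\theta=\theta_{u,v}$ put $\tilde\theta(\omega,n)=(\theta\omega,n-|u|+|v|)$ when $\omega\in[u]$ and $n\ge|u|$. On $\W\times\Omega$ this is the map $(ur,\omega)\mapsto(vr,\omega)$.
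\item For $a=\sum\varphi_\theta C_\theta\in A$, the operator $\tilde a$ on $C_0(\widetilde\Omega)$ is $\sum\varphi_\theta C_{\tilde\theta}$, where $\varphi_\theta$ is regarded as a function of the first coordinate of $\widetilde\Omega$. Clearly $\|\tilde a\|\le\|a\|$.
\item $\JJ$ is the closed span of the operators $\varphi C_{\tilde\theta}$ with $\varphi$ continuous and compactly supported. On $C_0(\W\times\Omega)$ it is $C(\Omega,\KK)$, where $\KK$ is the algebra of compact operators on $c_0(\W)$.
\end{itemize}
Multiplication by $\tilde a$ on either side preserves $\JJ$. Also $\widetilde{ab}-\tilde a\tilde b\in\JJ$, since for $a,b\in A_0$ the rows of this difference vanish at all large levels.

\begin{lemma}\label{lifting}
For each idempotent $p\in A$ there is an idempotent $Q\in\tilde p+\JJ$.
\end{lemma}

\begin{proof}
Put $\Delta=\tilde p^2-\tilde p\in C(\Omega,\KK)$, and complexify. Each $\Delta(\omega)$ has countable spectrum. So $\Omega$ has a finite clopen partition such that, on each piece $U$, some circle $|z|=r$ with $0<r<1/4$ misses the spectra of all the $\Delta(\omega)$. All our operators respect the sets $\W\times U$, so we may work on one of them.

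The curve $|\zeta^2-\zeta|=r$ consists of two ovals, around $0$ and around $1$. Since $(\zeta-\tilde p)(\zeta+\tilde p-1)=\zeta^2-\zeta-\Delta$, the operator $\zeta-\tilde p$ is invertible on this curve, and
\[
(\zeta-\tilde p)^{-1}\in\frac{\zeta+\tilde p-1}{\zeta^2-\zeta}+\JJ.
\]
Integration over the oval around $1$ gives a Riesz projection in $\tilde p+\JJ$. It is real because the oval is symmetric about the real axis.
\end{proof}

\begin{proposition}\label{kzero}
Each idempotent $p\in A$ has class zero in $K_0(A)$.
\end{proposition}

\begin{proof}
The idempotents $\chi_U$ and $\chi_{\rho_i(U)}$ are equivalent in $A$. So \ref{omega}(3) gives $[\chi_U]=0$ for all clopen $U$. We show that $[p]$ is an integer combination of such classes.

Take $Q$ from \ref{lifting} and $\varepsilon>0$ with $7\varepsilon\|2Q-1\|<1$. Choose $a\in A_0$ with $\|p-a\|<\varepsilon$. Choose $r\in\N$ and $c\in\JJ$ such that $\|Q-\tilde p-c\|<\varepsilon$, the rows and columns of $c$ are at levels at most $r$, and the words occurring in $a$ have length at most $r$. Let $m>4r$ be a power of $2$ with $4\pi r\|a\|/m<\varepsilon$. Write $j(\omega)\in\{0,\dots,m-1\}$ for the residue of $d(\omega)$ modulo $m$.

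From now on all operators are restricted to the invariant clopen set
\[
\{(\omega,j(\omega)+km):\omega\in\Omega,\ k\in\N\},
\]
which corresponds to $\W\times\{j=0\}$. Using the coordinate $k$, we regard them as matrices acting on $c_0(\N,C(\Omega))$. Let $\KK_A$ be the closure of the finite matrices over $A$, so that $K_0(\KK_A)=K_0(A)$. The restriction $\JJ_m=C(\{j=0\},\KK)$ of $\JJ$ is included in $\KK_A$. It is the closure of an increasing union of finite sums of real matrix algebras. So the image of $K_0(\JJ_m)$ in $K_0(A)$ is generated by classes $[\chi_U]$, and it is zero.

Let $E_{kl}$ be the matrix units. For a matrix $T$, let $T^\flat$ be $T$ moved one step down the diagonal, with zero row and column at $k=0$. Then $\JJ_m^\flat\subseteq\JJ_m$. Moreover $\tilde p-\tilde p^\flat\in\JJ_m$, as one checks first on $A_0$. Hence $Q-Q^\flat\in\JJ_m$. Both idempotents are two-sided multipliers of $\JJ_m$ and of $\KK_A$. By naturality, $[Q,Q^\flat]=0$ in $K_0(\KK_A)$. It remains to show that $Q$ is conjugate to $pE_{00}+Q^\flat$ by an invertible element of $1+\KK_A$.

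Split $a=a^0+a^++a^-$ by assigning the entry $\varphi_{\theta_{u,v}}(\omega)$ to $a^0$, $a^+$ or $a^-$ according as $j(\omega)-|u|+|v|$ lies in $[0,m)$, is at least $m$, or is negative. Put $T_1=\tilde a+c$ and $T_2=aE_{00}+T_1^\flat$. Then
\begin{align*}
T_1&=a^0\,Id+c'E_{00}+a^+\sum_{k\ge0}E_{k,k+1}+a^-\sum_{k\ge0}E_{k+1,k},\\
T_2&=a^0\,Id+c'E_{11}+a^+\Big(E_{00}+\sum_{k\ge1}E_{k,k+1}\Big)+a^-\Big(E_{00}+\sum_{k\ge1}E_{k+1,k}\Big),
\end{align*}
where $c'\in A$ has its rows and columns in $\{j\le r\}$. The rows of $a^+$ lie in $\{j\ge m-r\}$ and its columns in $\{j\le r\}$. For $a^-$ these roles are reversed.

Let $s(\omega)$ equal $\pi/2$ when $j(\omega)\le m/4$, equal $0$ when $j(\omega)\ge3m/4$, and be affine in $j(\omega)$ in between. Let $\Phi\in1+\KK_A$ be the matrix
\[
\begin{pmatrix}\cos s&-\sin s\\ \sin s&\cos s\end{pmatrix}
\]
in the coordinates $k=0,1$ and the identity in the others. Then $\|\Phi\|,\|\Phi^{-1}\|\le\sqrt2$. By the location of the rows and columns, conjugation by $\Phi$ carries the last three summands of $T_2$ exactly onto those of $T_1$. Across each entry of $a^0$ the function $s$ changes by at most $\pi r/m$. Therefore
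\[
\|\Phi T_2\Phi^{-1}-T_1\|\le4\pi r\|a\|/m<\varepsilon.
\]

We also have $\|Q-T_1\|<2\varepsilon$ and $\|pE_{00}+Q^\flat-T_2\|<2\varepsilon$. So the idempotent $P=\Phi(pE_{00}+Q^\flat)\Phi^{-1}$ satisfies $\|P-Q\|<7\varepsilon$, and $P-Q\in\KK_A$. The element $\Psi=1+(2Q-1)(P-Q)$ is thus invertible in $1+\KK_A$, and $\Psi P=Q\Psi$. Hence $[p]=[Q,Q^\flat]=0$.
\end{proof}

\section{Identifying the complemented subspaces}

Let $E$ be an $\ell_\infty$-free Banach space. We now specify the data of Section 3:
\begin{itemize}
\item $\omega_0$ is a point of $[0]$, $O$ is its orbit, and $H=\{\rho_w\omega_0:w\in\W\}$,
\item $X_0=c_0(O,E)\oplus_\infty c_0(O)$,
\item $N$ is the subspace $c_0(H)$ of the second summand.
\end{itemize}
The space $X_0/N$ is $\ell_\infty$-free by \ref{sums}, and it contains $E$ isometrically. Since $N^*=\ell_1$, the restriction map $X_+^*\to N^*$ has a right inverse. So $X^*=N^\perp$ is complemented in the $L_1$-space $X_+^*$, and \ref{dp} applies to all complemented subspaces of the powers of $X$.

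Let $\mathcal B(X)$ be the algebra of operators on $X$ and $\mathcal W(X)$ the ideal of weakly compact operators.

\begin{lemma}\label{calkin}
The algebras $A$ and $\mathcal B(X)/\mathcal W(X)$ are isomorphic.
\end{lemma}

\begin{proof}
Each $\theta\in\Theta$ moves only finitely many points of $H$ out of $H$. So $qa|N$ has finite rank for $a\in A_0$, and it is compact for $a\in A$. Extend the inclusion $N\to N^{**}=\ell_\infty$ to $X_+$ and compose it with $(qa|N)^{**}$. This gives a compact extension $K:X_+\to X$ of $qa|N$. Hence $qa-K=T_aq$ for some $T_a\in\mathcal B(X)$.

The requirement that $T_aq-qa$ be weakly compact determines $T_a$ modulo $\mathcal W(X)$. The identity
\[
T_aT_bq-qab=T_a(T_bq-qb)+(T_aq-qa)b
\]
shows that $a\mapsto T_a+\mathcal W(X)$ is a unital homomorphism. It is onto by \ref{few}. Its range is nonzero, since $X$ contains $c_0$. So it is injective by \ref{factor}.
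\end{proof}

\begin{lemma}\label{square}
$X\sim X^2\sim X\oplus\R$.
\end{lemma}

\begin{proof}
For clopen $U$ put $X_U=\chi_UX_+/c_0(H\cap U)$. Disjoint unions of clopen sets correspond to direct sums of these spaces. The operator $C_{\rho_i^{-1}}$ maps $\chi_UX_+$ isometrically onto $\chi_{\rho_i(U)}X_+$, and it maps $c_0(H\cap U)$ onto $c_0(\rho_i(H\cap U))$.

For $i=1,2$ we have $H\cap[i]=\rho_i(H)$, so $X_{\rho_i(U)}\sim X_U$. By \ref{omega}(3) we get $X_{U'}\sim X_U\oplus X_{U'}$, and hence $X\sim X_U\oplus X$ for each clopen $U$. In particular $X\sim X^2$.

On the other hand, $H\cap[0]$ consists of $\rho_0(H)$ and the one further point $\omega_0$. So $X\sim X_{[0]}\oplus\R$. It follows that $X\oplus\R\sim X\oplus X_{[0]}\oplus\R\sim X^2$.
\end{proof}

\begin{theorem}\label{main}
Let $E$ be a Banach space which contains no copy of $\ell_\infty$, and let $\mu\ge|E|$ be an infinite cardinal with $\mu^{\cc}=\mu$. Then $E$ is isometric to a subspace of a prime Banach space $X$ of density $\mu^+$ such that $X\sim X^2$.
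\end{theorem}

\begin{proof}
The space $X$ constructed above contains $E$. Its density is $\lambda=\mu^+$, since $|X|\le\lambda$ and $X$ contains $F(\lambda)$. By \ref{square}, $X\sim X^2$, and all closed finite-codimensional subspaces of $X$ are isomorphic to $X$.

Let $P$ be a projection of $X$ with infinite-dimensional range $Y$. It is not weakly compact by \ref{dp}. So it corresponds under \ref{calkin} to a nonzero idempotent $p\in A$.

By \ref{factor} and \ref{dp} there are $B,C\in\mathcal B(X)$ such that $BPC$ is Fredholm. Then $PC$ is left invertible on a closed finite-codimensional subspace of $X$. Hence $Y\sim X\oplus Y'$ for some $Y'$, and
\[
Y\sim X\oplus X\oplus Y'\sim X\oplus Y.
\]

By \ref{kzero} there are $n\ge1$ and rectangular matrices $b,c$ over $A$ with $bc=p\oplus1_n$ and $cb=1_n$. Lift them to operators $B:X^n\to X^{n+1}$ and $C:X^{n+1}\to X^n$. The operator $(P\oplus Id)B:X^n\to Y\oplus X^n$ and the restriction of $C$ to $Y\oplus X^n$ are inverse to each other modulo weakly compact operators. By \ref{dp} they are Fredholm. So $Y\oplus X^n\oplus\R^k\sim X^n\oplus\R^l$ for some $k,l$, and \ref{square} gives $Y\oplus X\sim X$. Therefore $Y\sim X$.
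\end{proof}

\begin{remark}\label{remarksb}
With $N=\{0\}$ the construction gives an $L_1$-predual $X_+\supseteq E$ without the Schroeder--Bernstein property. Indeed, $X_+\sim X_+^2$ as in \ref{square}, so $X_+$ and its hyperplanes are isomorphic to complemented subspaces of each other. But now the isomorphism of \ref{calkin} comes from an action of $A$. So each Fredholm operator is a weakly compact perturbation of an invertible one and has index zero. Thus $X_+$ is not isomorphic to its hyperplanes.
\end{remark}

\begin{corollary}
A Banach space is isomorphic to a subspace of a prime Banach space if and only if it is isomorphic to a subspace of $\ell_\infty$ or contains no copy of $\ell_\infty$. There are prime Banach spaces of arbitrarily large density.
\end{corollary}

\begin{proof}
A prime space which contains $\ell_\infty$ contains it as a complemented subspace, and so is isomorphic to it. The space $\ell_\infty$ is prime by \cite{lindenstrauss67}. The rest is Theorem \ref{main}.
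\end{proof}

\end{document}
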